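\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage[a4paper,margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\hv}{h_{\mathrm{vol}}}
\newcommand{\Min}{\mathcal{M}}
\newcommand{\tM}{\widetilde M}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\codim}{codim}

\begin{document}

\title{Geodesic flows with first integrals not in involution:
a sharp form of Kozlov's theorem in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A closed surface whose geodesic flow has a non-trivial analytic or polynomial
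first integral has non-negative Euler characteristic. The known extensions of
this theorem of Kozlov and Kolokoltsov to dimension $n$ mostly assume complete
integrability. We treat an arbitrary number of integrals, commuting or not, and
find the optimal bound that they impose on the volume entropy. It follows that
$2n-5$ is the largest number of independent integrals, apart from the energy,
compatible with a fundamental group of exponential growth ($n\geq3$). We also
exclude Killing tensors of a given rank on a $C^0$-neighbourhood of every
negatively curved metric. Whether the topology of a hyperbolic manifold alone
excludes a single integral remains open.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Basic definitions and description of the problem}

Let $(M,g)$ be a closed connected smooth Riemannian manifold of dimension
$n\geq2$, with universal cover $\tM$. We write $S=S^*M$ for the unit cotangent
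bundle and $\phi_t$ for the geodesic flow on $S$. The \emph{volume entropy} is
\[
 \hv(g)=\lim_{r\to\infty}\frac1r\log\Vol B(x,r)\,,\qquad B(x,r)\subset\tM\,.
\]
It is positive if and only if $\pi_1(M)$ has exponential growth.

\begin{definition}
A \emph{first integral} is a smooth function $F:S\to\R$ with
$F\circ\phi_t=F$. It is \emph{trivial} if it is constant. It is a
\emph{Killing tensor of rank $m$} if it is the restriction of a function on
$T^*M$ that is a homogeneous polynomial of degree $m$ in the momenta.
\end{definition}

\begin{definition}\label{def:system}
First integrals $F_1,\dots,F_k$ form an \emph{independent system} if
$dF_1\wedge\dots\wedge dF_k$ does not vanish identically on $S$, and if
either all $F_i$ are Killing tensors, or $g$ and all $F_i$ are real-analytic.
\end{definition}

\noindent The energy is constant on $S$, so it is not counted among the $F_i$.
Nothing is assumed about the Poisson brackets of the $F_i$, and in the case of
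Killing tensors the metric need only be smooth.

\smallskip
The problem of topological obstructions to first integrals goes back to Kozlov
\cite{Kozlov}. We study it in the following form: \emph{how many independent
integrals are compatible with exponential growth of $\pi_1(M)$, and what do
fewer integrals imply?} The model case is a manifold that admits a metric of
negative curvature.

\subsection{State of the art}

For $n=2$ a single non-trivial integral forces $\chi(M)\geq0$. This is due to
Kozlov \cite{Kozlov} in the analytic case and to Kolokoltsov \cite{Kolokoltsov}
for Killing tensors. In higher dimension, Taimanov \cite{Taimanov} proved that
$\pi_1(M)$ is virtually abelian if there is a complete commuting system of
analytic integrals; see \cite{Paternain} for the relation with entropy. The
theorem fails for smooth integrals \cite{BT}. Bolsinov and Jovanovi\'c
\cite[Section 3]{BJ} ask for topological obstructions to integrability by
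polynomial integrals.

Less is known for incomplete or non-commuting systems. A negatively curved
metric has no non-trivial integral because its geodesic flow is transitive.
The same holds for Killing tensors of metrics conformal to it \cite{DS}.
Matveev \cite{Matveev} proved that no metric on a closed hyperbolic manifold
has the quadratic integrals that come from a non-proportional geodesically
equivalent metric. Kruglikov and Matveev \cite{KM} showed that Killing tensors
of a given rank are absent on a $C^2$-open and dense set of metrics.

Finally, $\Ric\geq-(n-1)g$ implies $\hv\leq n-1$ by volume comparison, with
equality only for hyperbolic metrics \cite{LW}. Our main result lowers this
bound in the presence of integrals.

\subsection{A first look at the results}

\begin{theorem}\label{thm:main}
Let $\Ric\geq-(n-1)\kappa\,g$ with $\kappa\geq0$, and suppose that the geodesic
flow has an independent system of $k\geq1$ first integrals. Then
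\begin{equation}\label{eqn:main}
 \hv(g)^2\leq(n-1)\,d\,\kappa\,,\qquad
 d=\max\bigl\{0,\ n-2-\lfloor k/2\rfloor\bigr\}\,.
\end{equation}
For every $n\geq3$ and every $1\leq k\leq2n-5$, equality is attained with
$\kappa=1$ by an analytic metric and $k$ Killing tensors.
\end{theorem}

\noindent When $d=0$ the curvature drops out and the obstruction is purely
topological.

\begin{corollary}\label{cor:top}
Let $\pi_1(M)$ have exponential growth. If $n=2$, no metric on $M$ has an
independent system. If $n\geq3$, every independent system of every metric on
$M$ consists of at most $2n-5$ integrals, and this number is attained on
$\Sigma\times S^{n-2}$, where $\Sigma$ is a closed hyperbolic surface.
\end{corollary}

\noindent For $n=2$ this recovers the theorems of Kozlov and Kolokoltsov. For
$n=3$ it says that no smooth metric on such a manifold has two functionally
independent Killing tensors, commuting or not. In particular, it answers the
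question of \cite{BJ} affirmatively in dimension $3$. For one integral we
obtain a gap for the volume.

\begin{corollary}\label{cor:vol}
Let $(M,g_0)$ be a closed hyperbolic manifold, $n\geq3$. A metric $g$ on $M$
with
\[
 \Ric\geq-(n-1)g\qquad\text{and}\qquad
 \Vol(g)<\Bigl(\frac{n-1}{n-2}\Bigr)^{n/2}\Vol(g_0)
\]
has no non-trivial Killing tensor of any rank. If $g$ is analytic, it has no
non-trivial analytic first integral.
\end{corollary}

\noindent The factor equals $2\sqrt2$ for $n=3$ and exceeds $\sqrt e$ for all
$n$. The second theorem makes no assumption on the curvature of $g$.

\begin{theorem}\label{thm:C0}
There is a constant $c_n>0$, depending only on $n$, with the following
property. If $g_0$ is a negatively curved metric on $M$ and
\[
 g_0\leq g<\Bigl(1+\frac{c_n}{m^2}\Bigr)g_0\,,
\]
then $g$ has no non-trivial Killing tensor of rank at most $m$.
\end{theorem}

\noindent These results fall short of the strongest conceivable statement,
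namely that \emph{no} metric on a closed hyperbolic manifold of dimension
$n\geq3$ has a non-trivial Killing tensor or analytic integral. We do not prove
that statement.

\subsection{Structure and strategy of the paper}

Section~\ref{sec:prelim} collects facts on orders of vanishing, minimal
geodesics and Lyapunov exponents. The volume entropy is bounded by the entropy
of invariant measures carried by minimal geodesics. The difficulty is that the
integrals may be degenerate on the support of such a measure.

In Section~\ref{sec:action} we therefore let the linearised flow act on the
leading Taylor terms of the integrals, which we make independent by Ziglin's
method \cite{Ziglin}. This gives an invariant subbundle $T$ of codimension at
least $k$. In Section~\ref{sec:entropy} we treat separately the cases
$\codim T>k$ and $\codim T=k$. The first uses a variant of Ruelle's inequality
\cite{Ruelle}, and the second uses the Riccati equation.
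Section~\ref{sec:rays} is independent of these two sections and prepares
Theorem~\ref{thm:C0}. The theorems are proved in Sections~\ref{sec:proof1}
and~\ref{sec:proof2}.

We identify vectors and covectors by $g$, except in Section~\ref{sec:proof2}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Orders of vanishing}

For a smooth function or form $G$, let $\ord_zG\in\{0,1,\dots,\infty\}$ be the
order of its Taylor series at $z$. We call $G$ \emph{flat} at $z$ if
$\ord_zG=\infty$. If $G$ is a function of finite order $m$ at $z\in S$, its
\emph{leading term} is a well-defined non-zero homogeneous polynomial of degree
$m$ on $T_zS$.

\begin{lemma}\label{la:nonflat}
For an independent system, $dF_1\wedge\dots\wedge dF_k$ is nowhere flat on $S$.
\end{lemma}
\begin{proof}
In the analytic case this holds because $S$ is connected. For Killing tensors,
consider the form $\Theta=d|p|^2\wedge dF_1\wedge\dots\wedge dF_k$ on $T^*M$.
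It is invariant under the geodesic flow. In canonical coordinates its
coefficients are homogeneous polynomials in $p$ that depend smoothly on $x$.

Suppose that $dF_1\wedge\dots\wedge dF_k$ is flat on $S$ at $(x,p)$. By
homogeneity $\Theta$ is flat at $(x,p)$. Every $x$-derivative of a coefficient
of $\Theta$ is then a polynomial on $T^*_xM$ that is flat at $p$, hence zero.
So $\Theta$ is flat along the whole fibre $T^*_xM$. Every point of $M$ lies on
a geodesic through $x$. Therefore every fibre contains a non-zero covector at
which $\Theta$ is flat, and the same argument shows that $\Theta$ vanishes on
that fibre. Thus $\Theta=0$, contrary to Definition~\ref{def:system}.
\end{proof}

\subsection{Minimal geodesics}

A geodesic $\R\to M$ is \emph{minimal} if its lifts to $\tM$ minimise the
distance between any two of their points. A geodesic $[0,\infty)\to\tM$ with
this property is a \emph{ray}. The minimal geodesics form a compact invariant
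set $\Min\subset S$, which is non-empty if $\pi_1(M)$ is infinite.

\begin{proposition}[{\cite[Theorem 9.6.7]{KH}}]\label{prop:KH}
If $\pi_1(M)$ is infinite, the topological entropy of $\phi_t|_{\Min}$ is at
least $\hv(g)$.
\end{proposition}

\noindent By the variational principle, $\hv(g)\leq\sup_\mu h_\mu$, where $\mu$
runs over the ergodic invariant probability measures on $\Min$ and $h_\mu$ is
the entropy of $\phi_1$. From now until the end of Section~\ref{sec:entropy} we
fix such a measure $\mu$.

\subsection{The Riccati equation and Lyapunov exponents}

We have the invariant splitting $TS=\R X\oplus V$, where $X$ generates $\phi_t$
and $V$ is the contact distribution. The bundle $V$ has rank $2n-2$ and carries
an invariant symplectic form $\omega$. Its elements are the initial data
$(J,J')$ of normal Jacobi fields.

Minimal geodesics have no conjugate points. Green's construction
\cite{Green} thus gives a bounded Borel field $U$ of symmetric operators on
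the normal spaces, defined over $\Min$, which along every orbit satisfies
\begin{equation}\label{eqn:riccati}
 U'+U^2+R=0\,.
\end{equation}
Here $R$ is the Jacobi operator. The graph $L=\{(J,UJ)\}$ is an invariant
Lagrangian subbundle of $V|_{\Min}$.

Lyapunov exponents are always counted with multiplicity. The next lemma follows
the use of \eqref{eqn:riccati} by Freire and Ma\~n\'e \cite{FM}.

\begin{lemma}\label{la:squares}
Let $\Ric\geq-(n-1)\kappa\,g$. The Lyapunov exponents $\chi$ of $\mu$ on $V$
satisfy
\[
 \sum_{\chi>0}\chi^2=\sum_{\chi<0}\chi^2\leq(n-1)\kappa\,.
\]
\end{lemma}
\begin{proof}
Let $\lambda_i$ be the distinct exponents on $L$, with multiplicities $d_i$.
The form $\omega$ identifies $V/L$ with $L^*$, so the exponents on $V/L$ are
the $-\lambda_i$. Both sums in the claim therefore equal
$\sum_id_i\lambda_i^2$.

Since $U$ is bounded, we may measure $(J,UJ)\in L$ by $|J|$. Let
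$0=W_0\subset W_1\subset\cdots$ be the Oseledets filtration of $L$, viewed in
the normal spaces. Let $Q_i$ be the orthogonal projection onto
$W_i\cap W_{i-1}^\perp$. Because $J'=UJ$, the logarithmic derivative of the
volume of a transported basis of $W_i$ is $\tr((Q_1+\dots+Q_i)U)$. Birkhoff's
theorem gives $d_i\lambda_i=\int\tr(Q_iU)\,d\mu$. By the Cauchy--Schwarz
inequality,
\[
 \sum_id_i\lambda_i^2\leq\int\sum_i\tr\bigl((Q_iUQ_i)^2\bigr)\,d\mu
 \leq\int\tr U^2\,d\mu\,.
\]
Finally, the integral of the trace of \eqref{eqn:riccati} yields
$\int\tr U^2\,d\mu=-\int\Ric(z,z)\,d\mu(z)\leq(n-1)\kappa$.
\end{proof}

\section{The action of the flow on the leading terms of the integrals}
\label{sec:action}

Let $F_1,\dots,F_k$ be an independent system, and let $\mathcal A$ be the
algebra of real polynomials in $F_1,\dots,F_k$. The following is Ziglin's lemma
\cite{Ziglin}. We include its proof because our functions need not be analytic.

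\begin{lemma}\label{la:ziglin}
For every $z\in S$ there are $G_1,\dots,G_k\in\mathcal A$ that vanish at $z$ to
finite orders $m_i\geq1$ and whose leading terms are algebraically independent.
\end{lemma}
\begin{proof}
Consider all $k$-tuples in $\mathcal A$ that vanish at $z$ and for which
$\Omega=dG_1\wedge\dots\wedge dG_k$ is not flat at $z$. By
Lemma~\ref{la:nonflat}, $G_i=F_i-F_i(z)$ is one of them. For such a tuple the
orders $m_i$ are finite, and
\[
 \delta=\ord_z\Omega-\sum_i(m_i-1)
\]
is a non-negative integer. Choose a tuple with minimal $\delta$, and let $P_i$
be its leading terms.

Suppose that the $P_i$ are dependent. Give the variable $t_i$ the weight $m_i$,
and choose a weighted homogeneous polynomial $\rho(t_1,\dots,t_k)\neq0$ of least
weighted degree $e$ with $\rho(P)=0$. Choose $j$ with $\partial_j\rho\neq0$. By
the minimality of $e$ we have $(\partial_j\rho)(P)\neq0$, and so
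$\ord_z(\partial_j\rho)(G)=e-m_j$. On the other hand, $\ord_z\rho(G)>e$.

Replace $G_j$ by $\rho(G)$. This multiplies $\Omega$ by $(\partial_j\rho)(G)$,
so the new tuple is again of the kind considered. The number $\delta$ becomes
$\delta+e-\ord_z\rho(G)<\delta$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:T}
There are an invariant Borel set $A\subset\Min$ with $\mu(A)=1$, a continuous
invariant subbundle $T\subset V|_A$, and polynomial maps
$P_z:V_z/T_z\to\R^k$ depending continuously on $z\in A$, such that:
\begin{enumerate}
\item $P_{\phi_tz}\circ D\phi_t=P_z$, and $dP_z$ has rank $k$ at some point. In
particular $\codim T\geq k$ in $V$.
\item Put $\widehat T=T\oplus\R X$. For every compact $A'\subset A$ there is a
constant $C$ such that
\[
 \dist\bigl(\exp_z^{-1}z',\widehat T_z\bigr)\leq C\dist(z,z')^2
\]
for all $z\in A'$ and all $z'\in A$ with $\dist(z,z')\leq1/C$. Here $\exp$ and
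$\dist$ refer to a fixed Riemannian metric on $S$.
\end{enumerate}
\end{proposition}
\begin{proof}
For integers $N,m\geq0$, consider the space of polynomials $\rho$ of degree at
most $N$ with $\ord_z\rho(F)\geq m$. This subspace of a fixed finite-dimensional
space is a Borel function of $z$, and it is constant along orbits. By
ergodicity it is constant almost everywhere. There are countably many pairs
$(N,m)$. Hence there is an invariant set $A$ of full measure on which
$\ord_zG$ is independent of $z$, for every $G\in\mathcal A$.

Apply Lemma~\ref{la:ziglin} at one point of $A$. The $G_i$ have orders $m_i$ at
every $z\in A$; let $P_{i,z}$ be their leading terms. A weighted homogeneous
$\rho$ of degree $e$ annihilates these leading terms if and only if
$\ord_z\rho(G)>e$. This condition does not depend on $z\in A$. So the $P_{i,z}$
are algebraically independent for all $z\in A$, and their differentials are
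generically independent. Invariance of $G_i$ gives
$P_{i,\phi_tz}\circ D\phi_t=P_{i,z}$. Define
\[
 \widehat T_z=\{w\in T_zS:\ \partial_wP_{i,z}=0\text{ for all }i\}\,,\qquad
 T_z=\widehat T_z\cap V_z\,.
\]
The lowest-order term of the equation $X(G_i)=0$ shows that
$X(z)\in\widehat T_z$. Thus $\widehat T=T\oplus\R X$, and the $P_{i,z}$ descend
to $V_z/T_z$. The dimension of $T_z$ is constant along orbits, so after
shrinking $A$ it is constant. This proves (1).

For (2) we work in a chart. The space $\widehat T_z$ is the common kernel of the
linear forms
\[
 \partial^\alpha P_{i,z}=d(\partial^\alpha G_i)_z\,,\qquad|\alpha|=m_i-1\,.
\]
These forms depend continuously on $z$ and span a space of constant dimension.
Hence $\widehat T$ is continuous, and on compact subsets of $A$ the distance to
$\widehat T_z$ is bounded by a constant times the largest of their absolute
values. The function $\partial^\alpha G_i$ vanishes both at $z$ and at $z'$.
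Taylor's formula therefore gives
$d(\partial^\alpha G_i)_z(z'-z)=O(|z'-z|^2)$, which proves (2).
\end{proof}

\section{Entropy estimates}\label{sec:entropy}

\subsection{Ruelle's inequality along $T$}

The proof of the next lemma adapts Ruelle's counting argument \cite{Ruelle}.

\begin{lemma}\label{la:ruelle}
The entropy $h_\mu$ is at most the sum of the positive Lyapunov exponents on
$T$. It is also at most the sum of the absolute values of the negative ones.
\end{lemma}
\begin{proof}
The second claim is the first one for the reversed flow. Fix an integer
$N\geq1$ and put $f=\phi_N$. Let $\Lambda_N(z)=\prod_j\max\{1,s_j\}$, where the
$s_j$ are the singular values of $Df|_{\widehat T_z}$. This function is bounded
and continuous on $A$. Fix $\eta>0$ and a compact set $A'\subset A$ with
$\mu(A')>1-\eta$.

For small $\varepsilon$ let $\mathcal P_\varepsilon$ be a Borel partition of $S$
into cells of diameter at most $\varepsilon$, each containing a ball of radius
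$\varepsilon/4$. The Voronoi cells of a maximal $\varepsilon/2$-separated set
will do. For a cell $Y$, let $\nu(Y)$ be the number of cells that meet
$f(Y\cap A)$. Then
\begin{equation}\label{eqn:count}
 Nh_\mu=\lim_{\varepsilon\to0}h_\mu(f,\mathcal P_\varepsilon)\,,\qquad
 h_\mu(f,\mathcal P_\varepsilon)
 \leq H_\mu(f^{-1}\mathcal P_\varepsilon\,|\,\mathcal P_\varepsilon)
 \leq\sum_{\mu(Y)>0}\mu(Y)\log\nu(Y)\,.
\end{equation}
Since $f$ is Lipschitz, $\nu(Y)$ is bounded by a constant depending only on
$N$.

Suppose that $Y$ contains a point $z_Y\in A'$. By
Proposition~\ref{prop:T}(2), the set $\exp_{z_Y}^{-1}(Y\cap A)$ lies within
$O(\varepsilon^2)$ of the $\varepsilon$-ball of $\widehat T_{z_Y}$. For
sufficiently small $\varepsilon$, uniformly in $Y$, the set $f(Y\cap A)$ thus
lies in normal coordinates within distance $\varepsilon$ of an ellipsoid with
semi-axes $\varepsilon s_j$. Comparing volumes gives
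$\nu(Y)\leq C_0\Lambda_N(z_Y)$, where $C_0$ depends only on $\dim S$.

The cells that miss $A'$ have total measure at most $\eta$, and $\Lambda_N$ is
uniformly continuous on $A'$. Letting first $\varepsilon\to0$ and then
$\eta\to0$ in \eqref{eqn:count}, we obtain
\[
 Nh_\mu\leq\log C_0+\int\log\Lambda_N\,d\mu\,.
\]
By the Oseledets theorem, $\frac1N\int\log\Lambda_N\,d\mu$ converges to the sum
of the positive exponents on $\widehat T$. The exponent of $X$ is zero, and the
claim follows.
\end{proof}

\subsection{The case of codimension $k$}

Lemma~\ref{la:ruelle} alone loses one exponent when $k$ is even and
$\codim T=k$. In this case we use the minimality of the geodesics once more.

\begin{lemma}\label{la:borderline}
If $\codim T=k$, then $\mu$ has at most $n-1-k$ positive Lyapunov exponents.
\end{lemma}
\begin{proof}
Now $P_z$ is a polynomial map between spaces of dimension $k$. The values that
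it takes at its regular points form a non-empty open subset of $\R^k$, and this
subset is constant along orbits. By ergodicity some $y\in\mathbb Q^k$ belongs to
it for almost every $z$. The set
\[
 \Sigma_z=\{w\in V_z/T_z:\ P_z(w)=y,\ (dP_z)_w\text{ is invertible}\}
\]
is non-empty, discrete and semialgebraic, hence finite. The flow maps
$\Sigma_z$ bijectively onto $\Sigma_{\phi_tz}$.

The form $\omega$ identifies $(V_z/T_z)^*$ with the symplectic complement
$T_z^\omega$, which has dimension $k$. The components of $(dP_z)_w$, for
$w\in\Sigma_z$, therefore give a finite family $\mathcal J_z$ of normal Jacobi
fields. It spans $T_z^\omega$, depends measurably on $z$, and is preserved by
the flow.

For a normal Jacobi field $J$ put $E=J'-UJ$. Equation~\eqref{eqn:riccati} gives
$E'=-UE$, and hence $\langle J,E\rangle'=|E|^2$. So the measurable function
\[
 \psi(z)=\sum_{J\in\mathcal J_z}\langle J(0),E(0)\rangle
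\]
is non-decreasing along orbits. Since $\int\arctan\psi\,d\mu$ is preserved by
the flow, $\psi$ is constant along almost every orbit. Thus $E=0$ for all
$J\in\mathcal J_z$. This means that $T_z^\omega\subset L_z$, and so
$T_z^\omega$ is isotropic.

The sum of the norms of the elements of $\mathcal J_z$ is a finite measurable
function. By Poincar\'e recurrence, each of these elements stays bounded along
some sequence of times tending to $+\infty$, and along some sequence tending to
$-\infty$. Hence $T_z^\omega$ lies in the Oseledets space of the exponent $0$ in
$V_z$. That space is symplectic and contains an isotropic subspace of dimension
$k$, so its dimension is at least $2k$. The remaining exponents occur in pairs
$\pm\chi$, and the claim follows.
\end{proof}

\begin{proposition}\label{prop:measure}
Under the hypotheses of Theorem~\ref{thm:main}, $h_\mu^2\leq(n-1)\,d\,\kappa$.
\end{proposition}
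\begin{proof}
If $\codim T\geq k+1$, then $\dim T\leq2n-3-k$. So $T$ has at most
\[
 \Bigl\lfloor\frac{2n-3-k}{2}\Bigr\rfloor=n-2-\Bigl\lfloor\frac k2\Bigr\rfloor
\]
positive exponents, or at most that many negative ones. If $\codim T=k$, then by
Lemma~\ref{la:borderline} the number of positive exponents is at most
$n-1-k\leq n-2-\lfloor k/2\rfloor$, because $k\geq1$.

In both cases Lemma~\ref{la:ruelle} bounds $h_\mu$ by the sum of the absolute
values of at most $d$ exponents of one sign. The Cauchy--Schwarz inequality and
Lemma~\ref{la:squares} finish the proof.
\end{proof}

\section{First integrals along rays}\label{sec:rays}

In this section $M$ carries a negatively curved metric $g_0$, the metric $g$ is
arbitrary, and $F$ is a first integral of $g$ with $F(-z)=F(z)$. All distances
are taken in $\tM$.

Put $H=|p|_g$, and let $f$ be the positively $1$-homogeneous extension of $F$ to
$T^*M\setminus0$. Then $\{H,f\}=0$. For small $|\varepsilon|$ the function
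$H_\varepsilon=H+\varepsilon f$ is the dual norm of a reversible Finsler metric.
Let $d_\varepsilon$ be its distance, so that $d_0=d_g$. For $Y\subset\tM$ let
$B^\varepsilon_t(Y)$ be the closed $t$-neighbourhood of $Y$ with respect to
$d_\varepsilon$.

The following lemma is a form of the commutation of the Lax--Oleinik semigroups
of commuting convex Hamiltonians \cite{BaTo,Zavidovique}.

\begin{lemma}\label{la:balls}
For small $|\varepsilon|$, all $t>0$ and all $x\in\tM$, we have
$B^{-\varepsilon}_t(B^\varepsilon_t(x))=B^0_{2t}(x)$.
\end{lemma}
\begin{proof}
First let $2t$ be smaller than the injectivity radii of the three metrics. The
set $Y=B^{-\varepsilon}_t(B^\varepsilon_t(x))$ is a compact neighbourhood of
$x$. Let $z\in\partial Y$, and choose $y\in B^\varepsilon_t(x)$ with
$d_{-\varepsilon}(y,z)\leq t$. Since $z$ is not an interior point, the minimum of
$d_{-\varepsilon}(\cdot,z)$ on $B^\varepsilon_t(x)$ equals $t$ and is attained at
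$y$. Moreover $d_\varepsilon(x,y)=t$, as otherwise we could move $y$ towards
$z$.

By the Lagrange multiplier rule, the final covector of the
$H_\varepsilon$-geodesic from $x$ to $y$ is a positive multiple of the initial
covector of the $H_{-\varepsilon}$-geodesic from $y$ to $z$. The Hamiltonian
flows of $H_{\pm\varepsilon}$ commute with each other and with positive
rescalings of the fibres. The composition of their time-$t$ maps is the
time-$2t$ map of $H$. Hence $z$ lies on the $g$-sphere of radius $2t$ about
$x$.

The complement of this sphere has two components, and neither meets
$\partial Y$. The set $Y$ contains the inner one because it contains $x$. It
misses the outer one because it is compact. This proves the claim for small $t$.

The same holds with $\varepsilon$ replaced by $-\varepsilon$. So for small $t$
the operations $B^\varepsilon_t$ and $B^{-\varepsilon}_t$ on compact sets
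commute. As $(B^\varepsilon_t)^N=B^\varepsilon_{Nt}$, the general case follows by
iteration.
\end{proof}

\begin{lemma}\label{la:speed}
There are $\varepsilon_0,C>0$ with the following property. Let
$\sigma:[0,4\ell]\to\tM$ be a minimising unit speed $g$-geodesic on which $F=c$.
Then, for $0<\varepsilon\leq\varepsilon_0$,
\[
 \bigl|d_\varepsilon(\sigma(0),\sigma(\ell))-(1-\varepsilon c)\ell\bigr|
 \leq C\varepsilon^2\ell\,.
\]
\end{lemma}
\begin{proof}
The Finsler norm of $\sigma'$ is the maximum of $p(\sigma')$ over
$\{H_\varepsilon=1\}$. It is smooth in $\varepsilon$, with derivative $-c$ at
$\varepsilon=0$. By compactness it is at most $1-\varepsilon c+C\varepsilon^2$
for $|\varepsilon|\leq\varepsilon_0$, with a uniform $C$. This gives the upper
bound.

For the lower bound put $t=d_\varepsilon(\sigma(0),\sigma(\ell))$ and
$q=1+\varepsilon c+C\varepsilon^2$. If $\varepsilon_0$ is small, then $q>1/2$ and
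$t/q\leq3\ell$. The norm estimate for $-\varepsilon$ gives
$d_{-\varepsilon}(\sigma(\ell),\sigma(\ell+t/q))\leq t$. Since $\sigma$ is
minimising, Lemma~\ref{la:balls} yields $\ell+t/q\leq2t$. Therefore
\[
 t\geq\frac{q}{2q-1}\,\ell\geq(2-q)\ell
 =(1-\varepsilon c-C\varepsilon^2)\ell\,.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:rays}
The integral $F$ takes the same value on all rays of $g$.
\end{proposition}
\begin{proof}
Let $\sigma_1,\sigma_2$ be rays on which $F$ equals $c_1,c_2$, and fix a large
$\ell$. The geodesic flow of $g_0$ has a dense orbit; let $\tau$ be a lift of it
to $\tM$. For $i=1,2$ there is a deck transformation $\gamma_i$ such that $\tau$
passes within distance $1$ of both $\gamma_i\sigma_i(0)$ and
$\gamma_i\sigma_i(\ell)$.

Let $\sigma$ be a minimising $g$-geodesic that joins two points of $\tau$ lying
far before and far after these four passages. Let $c$ be the value of $F$ on
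$\sigma$. By the Morse lemma \cite[Theorem III.H.1.7]{BH}, $\sigma$ is at
bounded Hausdorff distance from the corresponding segment of $\tau$. So there is
a constant $D$, depending only on $g$ and $g_0$, such that for each $i$ the
points $\gamma_i\sigma_i(0)$ and $\gamma_i\sigma_i(\ell)$ are within distance $D$
of two points of $\sigma$. The $g$-distance of these two points differs from
$\ell$ by at most $2D$.

We apply Lemma~\ref{la:speed} to $\gamma_i\sigma_i$ and to the part of $\sigma$
between the two points. Since $d_\varepsilon$ is symmetric, their order is
irrelevant. We obtain $\varepsilon|c_i-c|\ell\leq C'(\varepsilon^2\ell+1)$, with
$C'$ independent of $\varepsilon$ and $\ell$. Hence
$|c_1-c_2|\leq2C'(\varepsilon+1/(\varepsilon\ell))$. Letting first
$\ell\to\infty$ and then $\varepsilon\to0$ proves the claim.
\end{proof}

\section{Proof of Theorem~\ref{thm:main} and of its corollaries}
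\label{sec:proof1}

If $\pi_1(M)$ is finite, then $\hv=0$ and \eqref{eqn:main} is trivial. Otherwise
\eqref{eqn:main} follows from Proposition~\ref{prop:KH}, the variational
principle and Proposition~\ref{prop:measure}. The following example shows that
equality occurs.

\begin{example}\label{ex:sharp}
For $1\leq d\leq n-2$, let $N_d$ be a closed manifold of dimension $d+1$ and
constant curvature $-(n-1)/d$. Its Ricci curvature is $-(n-1)$ and its volume
entropy is $\sqrt{(n-1)d}$. The product of $N_d$ with round spheres and circles
has the same volume entropy and satisfies $\Ric\geq-(n-1)g$.

The angular momentum $T^*S^j\to\mathfrak{so}(j+1)^*$ has generic rank $2j-1$. So
we find $k$ independent linear integrals on the unit cotangent bundle of
\[
 \begin{cases}
 N_{n-1-j}\times S^j & \text{for }k=2j-1,\quad1\leq j\leq n-2\,,\\
 N_{n-2-j}\times S^j\times S^1 & \text{for }k=2j,\quad1\leq j\leq n-3\,.
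 \end{cases}
\]
In both cases the index of $N$ is $n-2-\lfloor k/2\rfloor$, so equality holds in
\eqref{eqn:main}.
\end{example}

This completes the proof of Theorem~\ref{thm:main}.

\begin{proof}[Proof of Corollary~\ref{cor:top}]
Every metric on $M$ satisfies the curvature hypothesis for some $\kappa$. If
$k\geq\max\{1,2n-4\}$, then $d=0$ and so $\hv=0$. This contradicts the
exponential growth of $\pi_1(M)$. The value $2n-5$ is attained by the case
$j=n-2$ of Example~\ref{ex:sharp}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:vol}]
Besson, Courtois and Gallot \cite{BCG} proved that every metric $g$ on $M$
satisfies $\hv(g)^n\Vol(g)\geq(n-1)^n\Vol(g_0)$. A non-trivial integral of the
stated kind is an independent system with $k=1$, so it would give
$\hv(g)^2\leq(n-1)(n-2)$. The two inequalities together contradict the
assumption on the volume.
\end{proof}

\section{Proof of Theorem~\ref{thm:C0}}\label{sec:proof2}

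We prove a more precise inequality. Let $\mu_0$ be the normalised Liouville
measure on the unit tangent bundle of $g_0$, and let $\tau_v$ be a lift to $\tM$
of the $g_0$-geodesic with initial vector $v$. By subadditivity, the
\emph{geodesic stretch} (compare \cite{Knieper})
\[
 I=\inf_{t>0}\frac1t\int d_g(\tau_v(0),\tau_v(t))\,d\mu_0(v)
\]
is also the limit as $t\to\infty$. Let $\lambda(x)$ be the largest eigenvalue of
$g$ with respect to $g_0$ at $x$, and let $\bar\lambda$ be its mean with respect
to the volume of $g_0$.

\begin{proposition}\label{prop:stretch}
If $g_0$ is negatively curved and $g$ has a non-trivial Killing tensor of rank
at most $m$, then $\bar\lambda\geq(1+c_n/m^2)I^2$, where $c_n>0$ depends only on
$n$.
\end{proposition}
\begin{proof}
In this proof, norms and distances in the cotangent spaces, as well as the
identification $v\mapsto v^\flat$, refer to $g_0$ unless marked otherwise.

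\smallskip\noindent\emph{The covectors of rays lie on an algebraic cone.}
Let $F$ be the Killing tensor and $r\leq m$ its rank. By
Proposition~\ref{prop:rays}, $F^2$ takes one value $c$ on all rays. So the
initial covectors of the rays from $x$ lie in the cone
\[
 Z_x=\{p\in T_x^*M:\ Q(x,p)=0\}\,,\qquad Q=F^2-c\,|p|_g^{2r}\,.
\]
By Lemma~\ref{la:nonflat}, $dF$ is nowhere flat on $S$, and hence neither is
$dQ=2F\,dF$. The zero set of $Q$ in $S$ is therefore contained in a countable
union of hypersurfaces. It follows that $Q(x,\cdot)$ is a non-zero polynomial
of degree at most $2m$ for almost every $x$.

By Wongkew's theorem \cite{Wongkew}, the points of the unit ball of $\R^n$
within distance $\delta$ of the zero set of such a polynomial fill a volume of
at most $C_n\sum_{j=1}^n(2m\delta)^j$. As $Z_x$ is a cone, there is thus
$a_n>0$ such that at least half of the unit sphere has distance at least
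$a_n/m$ from $Z_x$. With $c_n=a_n^2/2$, and writing $x$ for the base point of
$v$, we get
\begin{equation}\label{eqn:far}
 \int\dist(v^\flat,Z_x)^2\,d\mu_0(v)\geq\frac{c_n}{m^2}\,.
\end{equation}

\smallskip\noindent\emph{The covectors of rays are close to all directions on
average.}
The exponential maps of $(\tM,g_0)$ are diffeomorphisms, and cut loci have
measure zero. Hence, for almost every $(v,s)$ with $s>0$, the point $\tau_v(s)$
is not in the $g$-cut locus of $\tau_v(0)$. Let $p(v,s)$ then be the initial
$g$-unit covector of the minimising $g$-geodesic between these points.

For fixed $t$ and almost every $v$, the Lipschitz function
$u\mapsto d_g(\tau_v(u),\tau_v(t))$ has derivative
$-p(\tau_v'(u),t-u)(\tau_v'(u))$ for almost every $u\in[0,t]$. We integrate over
$u$ and $v$ and use the invariance of $\mu_0$. This gives
\[
 \frac1t\int_0^t\!\!\int p(v,s)(v)\,d\mu_0\,ds
 =\frac1t\int d_g(\tau_v(0),\tau_v(t))\,d\mu_0\geq I\,.
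\]
Since $|p(v,s)|^2\leq\lambda(x)$, it follows that
\[
 \frac1t\int_0^t\!\!\int|p(v,s)-Iv^\flat|^2\,d\mu_0\,ds\leq\bar\lambda-I^2
 \qquad\text{for all }t>0\,.
\]
So there is a sequence $s_j\to\infty$ such that $p(\cdot,s_j)$ is defined almost
everywhere and
\[
 \int|p(v,s_j)-Iv^\flat|^2\,d\mu_0\leq\bar\lambda-I^2+\frac1j\,.
\]
For fixed $v$, every accumulation point of $p(v,s_j)$ is the initial covector of
a ray from $x$, and thus lies in $Z_x$. Fatou's lemma and the homogeneity of
$Z_x$ now yield
\[
 I^2\int\dist(v^\flat,Z_x)^2\,d\mu_0(v)\leq\bar\lambda-I^2\,.
\]
Together with \eqref{eqn:far}, this proves the proposition.
\end{proof}

Under the hypotheses of Theorem~\ref{thm:C0} we have $I\geq1$ and
$\bar\lambda<1+c_n/m^2$. By Proposition~\ref{prop:stretch}, $g$ has no
non-trivial Killing tensor of rank at most $m$. \qed

\begin{thebibliography}{99}

\bibitem{BaTo} G.~Barles, A.~Tourin, \emph{Commutation properties of semigroups
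for first-order Hamilton--Jacobi equations and application to multi-time
equations}, Indiana Univ. Math. J. 50 (2001), 1523--1544.

\bibitem{BCG} G.~Besson, G.~Courtois, S.~Gallot, \emph{Entropies et rigidit\'es
des espaces localement sym\'etriques de courbure strictement n\'egative}, Geom.
Funct. Anal. 5 (1995), 731--799.

\bibitem{BJ} A.~V.~Bolsinov, B.~Jovanovi\'c, \emph{Integrable geodesic flows on
Riemannian manifolds: construction and obstructions}, arXiv:math-ph/0307015.

\bibitem{BT} A.~V.~Bolsinov, I.~A.~Taimanov, \emph{Integrable geodesic flows
with positive topological entropy}, Invent. Math. 140 (2000), 639--650.

\bibitem{BH} M.~R.~Bridson, A.~Haefliger, \emph{Metric Spaces of Non-Positive
Curvature}, Springer, 1999.

\bibitem{DS} N.~S.~Dairbekov, V.~A.~Sharafutdinov, \emph{On conformal Killing
symmetric tensor fields on Riemannian manifolds}, Siberian Adv. Math. 21 (2011),
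1--41.

\bibitem{FM} A.~Freire, R.~Ma\~n\'e, \emph{On the entropy of the geodesic flow
in manifolds without conjugate points}, Invent. Math. 69 (1982), 375--392.

\bibitem{Green} L.~W.~Green, \emph{A theorem of E.~Hopf}, Michigan Math. J. 5
(1958), 31--34.

\bibitem{KH} A.~Katok, B.~Hasselblatt, \emph{Introduction to the Modern Theory
of Dynamical Systems}, Cambridge University Press, 1995.

\bibitem{Knieper} G.~Knieper, \emph{Volume growth, entropy and the geodesic
stretch}, Math. Res. Lett. 2 (1995), 39--58.

\bibitem{Kolokoltsov} V.~N.~Kolokoltsov, \emph{Geodesic flows on
two-dimensional manifolds with an additional first integral that is polynomial
with respect to velocities}, Izv. Akad. Nauk SSSR Ser. Mat. 46 (1982),
994--1010.

\bibitem{Kozlov} V.~V.~Kozlov, \emph{Topological obstructions to the
integrability of natural mechanical systems}, Soviet Math. Dokl. 20 (1979),
1413--1415.

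\bibitem{KM} B.~Kruglikov, V.~S.~Matveev, \emph{The geodesic flow of a generic
metric does not admit nontrivial integrals polynomial in momenta}, Nonlinearity
29 (2016), 1755--1768.

\bibitem{LW} F.~Ledrappier, X.~Wang, \emph{An integral formula for the volume
entropy with applications to rigidity}, J. Differential Geom. 85 (2010),
461--477.

\bibitem{Matveev} V.~S.~Matveev, \emph{Hyperbolic manifolds are geodesically
rigid}, Invent. Math. 151 (2003), 579--609.

\bibitem{Paternain} G.~P.~Paternain, \emph{On the topology of manifolds with
completely integrable geodesic flows}, Ergodic Theory Dynam. Systems 12 (1992),
109--121.

\bibitem{Ruelle} D.~Ruelle, \emph{An inequality for the entropy of
differentiable maps}, Bol. Soc. Brasil. Mat. 9 (1978), 83--87.

\bibitem{Taimanov} I.~A.~Taimanov, \emph{Topological obstructions to
integrability of geodesic flows on non-simply-connected man\-i\-folds}, Math.
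USSR-Izv. 30 (1988), 403--409.

\bibitem{Wongkew} R.~Wongkew, \emph{Volumes of tubular neighbourhoods of real
algebraic varieties}, Pacific J. Math. 159 (1993), 177--184.

\bibitem{Zavidovique} M.~Zavidovique, \emph{Weak KAM for commuting
Hamiltonians}, Nonlinearity 23 (2010), 793--808.

\bibitem{Ziglin} S.~L.~Ziglin, \emph{Branching of solutions and nonexistence of
first integrals in Hamiltonian mechanics.~I}, Funct. Anal. Appl. 16 (1982),
181--189.

\end{thebibliography}

\end{document}
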